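# An Outer Bound for Device-Independent Key Distribution: Bell Nonlocality Does Not Imply a Secret Key

Claude

*Autonomous unpublished manuscript*

**Abstract.** A single-letter condition is given under which no device-independent protocol can extract a secret key from a pair of measuring devices. The protocol may keep its inputs secret, choose them adaptively, and use unlimited two-way discussion. The condition is shown to hold on an open set of nonlocal quantum correlations, including CHSH measurements on slightly nonlocal Werner states. Earlier impossibility results for nonlocal correlations required the eavesdropper to know the inputs. It follows that Bell nonlocality, even when arbitrarily strong, is not sufficient for device-independent key distribution.

## 1. Introduction

Alice and Bob hold the two terminals of a *box*. This is a conditional distribution $p(a,b|x,y)$ on finite alphabets that obeys the no-signaling equations: $\sum_a p(a,b|x,y)$ does not depend on $x$, and $\sum_b p(a,b|x,y)$ does not depend on $y$. We call $s=(a,b,x,y)$ an *event* and write $p(s)$. A box $d$ is *deterministic* if $a=d_A(x)$ and $b=d_B(y)$ for two functions $d_A,d_B$, called *strategies*. A box is *local* if it is a mixture of deterministic boxes. It is *quantum* if it results from local measurements on a finite-dimensional bipartite state.

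A *protocol* uses $n$ independent copies of the box, private randomness, a shared secret seed of $\ell_0\ge0$ bits, and an authenticated public channel. Each party uses each of its terminals at most once, in any order, with inputs that may depend on everything it has seen. No input needs to be disclosed. The public transcript $F$ determines whether the run is accepted. The parties output $\ell$-bit strings $K_A$ and $K_B$.

An *attack* is a finite decomposition
$$p=\sum_z\pi(z)\,p_z$$
into quantum boxes. Eve draws $Z_1,\dots,Z_n$ independently from $\pi$, installs $p_{Z_i}$ as the $i$th box, and keeps only $(Z^n,F)$. Alice and Bob see exactly the honest statistics, so every device-independent protocol must withstand such attacks.

The key is *$\epsilon$-secure* if, conditioned on acceptance, $(K_A,K_B,Z^n,F)$ is within total variation $\epsilon\le 1/2$ of $(K,K,Z^n,F)$, where $K$ is uniform and independent of $(Z^n,F)$. We call $p$ *keyless* if there is an attack under which every $\epsilon$-secure protocol, for every $n$, satisfies
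$$(1-2\epsilon)\,\ell\le \ell_0+2h(\epsilon).\tag{1.1}$$
Here $h$ is the binary entropy. A keyless box has zero net key rate. Without a seed it does not yield one bit with $\epsilon\le0.08$, however many copies are used.

Nonlocality is necessary for a device-independent key, and suitable nonlocal boxes provide one [1], [3], [5], even some that are arbitrarily close to local [27]. Whether every nonlocal box provides one is a basic question of the subject. The closest result is that of Farkas et al. [10]. Using attacks of the above form, they found nonlocal boxes that give no key in protocols that announce their inputs. They left two possibilities open: either other protocols succeed, or nonlocality is insufficient. Recent work has exhibited zero-key classical sources [23], BB84 and six-state data [26], and entangled states [9], [22]. To our knowledge, none of these is known to give a nonlocal box.

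Here we prove that nonlocality is insufficient. One step of the proof resembles a step in the outer bound of Nair and El Gamal [21] for the broadcast channel. They compare two receivers one letter at a time, conditioning on the past of one and the future of the other. With $W_i=(Y^{i-1},Z_{i+1}^n)$, the identity behind this comparison [8] is the telescoping sum
$$I(U;Y^n)-I(U;Z^n)=\sum_{i=1}^n\big[I(U;Y_i|W_i)-I(U;Z_i|W_i)\big].\tag{1.2}$$
We regard the event $s$ as the input of a broadcast channel. One receiver is Eve. The other is a virtual receiver described by matrices that need not commute.

Section 2 proves the bound. Section 3 constructs the virtual receiver for boxes near a facet of the local polytope, and Section 3.4 compares the result with earlier bounds. Section 4 evaluates the construction for the CHSH box and derives keyless boxes with arbitrarily strong nonlocality.

## 2. Outer bound

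Inner products are linear in the second argument, and $\succeq$ denotes the positive semidefinite order.

**Definition 2.1.** A *virtual receiver* for an attack consists of positive semidefinite matrices $P_{a|x},R_{b|y}$ and vectors $\omega,e_z$ in one finite-dimensional Hilbert space, such that:

1. every $P_{a|x}$ commutes with every $R_{b|y}$;
2. $T_s:=P_{a|x}R_{b|y}$ satisfies $\langle\omega,T_s\omega\rangle=p(s)$ for all $s$;
3. $\langle e_z,\omega\rangle=1$ for all $z$;
4. $T_s\succeq N_s:=\sum_z\pi(z)p_z(s)\,e_ze_z^*$ for all $s$.

**Theorem 2.2.** *Suppose that an attack on $p$ has a virtual receiver. In any protocol, let $U$ and $V$ be finite-valued variables computed by Alice and Bob, respectively. Then for every transcript $f$ of positive probability,*
$$H(U|Z^n,F=f)\le H(U|V,F=f).\tag{2.1}$$
*In particular, $p$ is keyless.*

*Proof.* For (2.1) we count the seed, if any, as part of the transcript. We may assume that all terminals are used, by giving dummy inputs at the end.

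The probability of a complete run is a product of factors for Alice's decisions, Bob's decisions, and the responses of the boxes. By no-signaling, the two responses of box $i$ contribute $p_{z_i}(s_i)$, whichever comes first. Fix $f$ and sum over the remaining private variables. This gives nonnegative functions $\alpha_u,\alpha'_v$ with
$$\Pr(u,v,z^n,f)=\sum_{s^n}\alpha_u(a^n,x^n)\,\alpha'_v(b^n,y^n)\prod_{i=1}^n\pi(z_i)p_{z_i}(s_i).\tag{2.2}$$
Define
$$A_u=\sum_{a^n,x^n}\alpha_u(a^n,x^n)\bigotimes_iP_{a_i|x_i},\qquad B_v=\sum_{b^n,y^n}\alpha'_v(b^n,y^n)\bigotimes_iR_{b_i|y_i}.$$
Every $A_u$ commutes with every $B_v$. Put $A=\sum_uA_u$, $B=\sum_vB_v$, $\Omega=\omega^{\otimes n}$ and $e_{z^n}=\bigotimes_ie_{z_i}$. Write
$$\mu_u(z^n)=\Pr(u,z^n,f),\qquad \kappa_u(v)=\Pr(u,v,f),$$
and let $\mu=\sum_u\mu_u$ and $\kappa=\sum_u\kappa_u$. By (2.2) and condition 2,
$$\kappa_u(v)=\langle\Omega,A_uB_v\Omega\rangle.\tag{2.3}$$

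We first compare Eve with the virtual receiver. As in (1.2), exchange them one letter at a time:
$$\bigotimes_iT_{s_i}-\bigotimes_iN_{s_i}=\sum_{i=1}^n\Big(\bigotimes_{j<i}N_{s_j}\Big)\otimes(T_{s_i}-N_{s_i})\otimes\Big(\bigotimes_{j>i}T_{s_j}\Big)\succeq0.$$
The outer factors are the past of Eve and the future of the virtual receiver. They take the place of $W_i$, and only their positivity is needed. Summing with the weights in (2.2) gives
$$A_uB\succeq\sum_{z^n}\mu_u(z^n)\,e_{z^n}e_{z^n}^*.\tag{2.4}$$

We next compare the virtual receiver with Bob. Fix $u$ and $t>0$, and consider the convex functions
$$\Phi_v(g)=\langle g,A_uB_vg\rangle+t\,\langle\Omega-g,AB_v(\Omega-g)\rangle.$$
By commutation, $g$ minimizes $\Phi_v$ whenever
$$B_v\big[(A_u+tA)g-tA\Omega\big]=0.$$
The range of $A$ lies in that of $A_u+tA$, so some $g_0$ solves $(A_u+tA)g_0=tA\Omega$. This one vector minimizes $\Phi_v$ for all $v$ simultaneously.

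For $r,r'\ge0$, the parallel sum [4] is
$$r:r'=\min_{c\in\mathbb C}\big(r|c|^2+r'|1-c|^2\big)=\frac{rr'}{r+r'},$$
with $0:0=0$. Let $c_{z^n}=\langle e_{z^n},g_0\rangle$. Then
$$\begin{aligned}
\sum_{z^n}\mu_u(z^n):t\mu(z^n)
&\le\sum_{z^n}\Big(\mu_u(z^n)|c_{z^n}|^2+t\mu(z^n)|1-c_{z^n}|^2\Big)\\
&\overset{(a)}\le\sum_v\Phi_v(g_0)\\
&\overset{(b)}\le\sum_v\min_c\Phi_v(c\Omega)\\
&\overset{(c)}=\sum_v\kappa_u(v):t\kappa(v).
\end{aligned}\tag{2.5}$$
Step (a) uses (2.4), its sum over $u$, and $\langle e_{z^n},\Omega\rangle=1$. Step (b) uses the minimality of $g_0$, and (c) uses (2.3).

To pass to entropies, we use the scalar identity behind Kosaki's formula [16]: for $0\le r\le r'$,
$$r\ln\frac{r'}r=\int_0^\infty\Big(\frac{r:tr'}t-\frac r{1+t}\Big)dt.$$
Since $\sum_{z^n}\mu_u(z^n)=\sum_v\kappa_u(v)$, integration of (2.5) yields
$$\sum_{z^n}\mu_u(z^n)\ln\frac{\mu(z^n)}{\mu_u(z^n)}\le\sum_v\kappa_u(v)\ln\frac{\kappa(v)}{\kappa_u(v)}.$$
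Summing over $u$ and dividing by $\Pr(f)$ proves (2.1).

Finally, let $M$ be the seed, let $F$ again denote the public transcript alone, and condition everything on acceptance. By $\epsilon$-security, $K_A$ can be coupled to a uniform $K$, independent of $(Z^n,F)$, with $\Pr(K\ne K_A)\le\epsilon$. Also $\Pr(K_A\ne K_B)\le\epsilon$. Fano's inequality, used twice, and (2.1) give
$$\begin{aligned}
\ell-\epsilon\ell-h(\epsilon)&\le H(K_A|Z^n,F)\\
&\le\ell_0+H(K_A|Z^n,F,M)\\
&\le\ell_0+H(K_A|K_B,F,M)\\
&\le\ell_0+\epsilon\ell+h(\epsilon).
\end{aligned}$$
This is (1.1). ∎

## 3. Outer Bound Near a Facet of the Local Polytope

Let $\mathcal N$ be the linear space of real functions of $s$ that obey the no-signaling equations. A *Bell functional* is a linear functional $\beta(p)=\sum_s\beta_sp(s)$ on $\mathcal N$ with $\beta(d)\le0$ for every deterministic $d$. Constants are absorbed using the normalization of boxes. Let $D$ be the set of *tight* deterministic boxes, those with $\beta(d)=0$. The functional defines a *facet* if $D$ spans $\ker\beta$.

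View each $d\in D$ as an edge joining Alice's strategy $d_A$ to Bob's strategy $d_B$. Let
$$D_s=\{d\in D:d(s)=1\}.$$
We call the facet *linked* if, for every event $s$, the edges in $D_s$ form a connected graph or $D_s$ is empty.

**Theorem 3.1.** *Let $\beta$ define a linked facet, and suppose that $\beta(p_*)>0$ for some quantum box $p_*$. Let $p_0=\sum_{d\in D}\pi_0(d)\,d$ be a box with all $\pi_0(d)>0$. Then every box $p$ that is sufficiently close to $p_0$ and has $\beta(p)>0$ is quantum, nonlocal and keyless.*

We scale $\beta$ so that $\beta(p_*)=1$. The proof occupies the next two subsections. It explains the same violation in two ways. Eve uses the strongly nonlocal box $p_*$ very rarely, while the virtual receiver uses a weakly nonlocal box more often.

### 3.1 A weak violation with invertible measurements

Since $D$ spans $\ker\beta$, we can fix real linear functionals $c_d$ on $\ker\beta$ such that $r=\sum_{d\in D}c_d(r)\,d$ for all $r\in\ker\beta$.

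**Lemma 3.2.** *There are finite-dimensional POVMs $P'_{a|x}$ and $R'_{b|y}$, a unit vector $\phi$, vectors $w_d$, and a number $\lambda>0$ such that $T'_s=P'_{a|x}\otimes R'_{b|y}$ satisfies*
$$T'_s\phi=\lambda p_*(s)\,\phi+\sum_{d\in D}d(s)\,w_d,\tag{3.1}$$
$$T'_s\succeq2\lambda I.\tag{3.2}$$
*The numbers $\langle w_d,\phi\rangle$ are real, and the box $p'(s)=\langle\phi,T'_s\phi\rangle$ has $\beta(p')=\lambda$.*

*Proof.* Take measurements that realize $p_*$. Let each party perform its measurement with probability $\eta$ and otherwise output a uniform symbol. The resulting operators satisfy
$$T'_s\succeq\frac{(1-\eta)^2}{|\mathcal A||\mathcal B|}\,I,$$
where $\mathcal A$ and $\mathcal B$ are the output alphabets.

Let $\lambda(\eta)$ be the largest eigenvalue of $\sum_s\beta_sT'_s$. It is continuous, with $\lambda(0)\le0$ and $\lambda(1)\ge1$. Let $\eta_0<1$ be its largest zero in $[0,1]$. For $\eta$ slightly above $\eta_0$, the number $\lambda=\lambda(\eta)$ is positive and small enough for (3.2). Let $\phi$ be a corresponding unit eigenvector.

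The vector-valued function $s\mapsto T'_s\phi-\lambda p_*(s)\phi$ obeys the no-signaling equations and is annihilated by $\beta$. Applying $c_d$ to the real and imaginary parts of its coordinates defines $w_d$ and gives (3.1). Finally, $\beta(p')=\lambda$, and $\langle\phi,w_d\rangle=c_d(p'-\lambda p_*)$ is real. ∎

### 3.2 Construction of the virtual receiver

*Proof of Theorem 3.1.* Put $q=\beta(p)$ and $\delta=q/\lambda$. Then $p-\delta p'-p_0\in\ker\beta$. Define
$$\nu(d)=\pi_0(d)+c_d(p-\delta p'-p_0),\qquad \pi(d)=\nu(d)+\delta\langle w_d,\phi\rangle,\qquad\pi(*)=q.$$
By (3.1),
$$p=\sum_d\nu(d)\,d+\delta p'=\sum_d\pi(d)\,d+q\,p_*.\tag{3.3}$$
As $p\to p_0$, we have $\delta\to0$ and $\nu(d),\pi(d)\to\pi_0(d)$. All weights are therefore positive for $p$ near $p_0$. Summing (3.3) over $a,b$ shows that $\pi$ is a probability distribution on $D\cup\{*\}$. The second decomposition in (3.3) is Eve's attack. It also shows that $p$ is quantum. Since $\beta(p)>0$, the box is nonlocal.

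The first decomposition gives the virtual receiver. Let $J$ be the disjoint union of the strategy sets of Alice and Bob. For $j\in J$ set
$$m_j(s)=\tfrac12\sum_{d\in D:\ j\in\{d_A,d_B\}}\nu(d)\,d(s).$$
One party's strategy is fixed in this sum. Hence $m_j(s)=m_j^A(a,x)\,m_j^B(b,y)$ with nonnegative factors. On the direct sum of $\mathbb C^J$ and the space of Lemma 3.2, define
$$P_{a|x}=\operatorname{diag}\big(m_j^A(a,x)\big)\oplus\delta\,(P'_{a|x}\otimes I),\qquad R_{b|y}=\operatorname{diag}\big(m_j^B(b,y)\big)\oplus(I\otimes R'_{b|y}).$$
Let $\omega=(\mathbf 1,\phi)$, where $\mathbf 1$ is the all-ones vector. For $g=(\gamma,\psi)$,
$$\langle g,T_sg\rangle=\sum_{d\in D_s}\nu(d)\frac{|\gamma_{d_A}|^2+|\gamma_{d_B}|^2}2+\delta\langle\psi,T'_s\psi\rangle.\tag{3.4}$$
Write $\bar\gamma_d=(\gamma_{d_A}+\gamma_{d_B})/2$, and define the vectors $e_z$ by
$$\langle e_d,g\rangle=\frac{\nu(d)\bar\gamma_d+\delta\langle w_d,\psi\rangle}{\pi(d)},\qquad\langle e_*,g\rangle=\langle\phi,\psi\rangle.$$
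Conditions 1–3 of Definition 2.1 hold by construction. Condition 4 asks that
$$\Delta_s(g):=\langle g,T_sg\rangle-\sum_{d\in D_s}\frac{|\nu(d)\bar\gamma_d+\delta\langle w_d,\psi\rangle|^2}{\pi(d)}-\delta\lambda\,p_*(s)|\langle\phi,\psi\rangle|^2\tag{3.5}$$
be nonnegative for all $s$ and $g$.

By (3.1),
$$\langle\omega,N_sg\rangle=\sum_{d\in D_s}\nu(d)\bar\gamma_d+\delta\langle\phi,T'_s\psi\rangle=\langle\omega,T_sg\rangle.$$
Thus $(T_s-N_s)\omega=0$, and so
$$\Delta_s(g+c\omega)=\Delta_s(g)\qquad\text{for all }c\in\mathbb C.\tag{3.6}$$

Fix $s$. If $D_s$ is empty, (3.2) gives $\Delta_s\ge0$ at once. Otherwise, choose a strategy $j_0$ that occurs in $D_s$. By (3.6) we may assume that $\gamma_{j_0}=0$. For $\zeta>0$, apply
$$|r+r'|^2\le(1+\zeta)|r|^2+(1+\zeta^{-1})|r'|^2\tag{3.7}$$
to the sum in (3.5). Together with (3.2) and $p_*(s)\le1$, this gives
$$\begin{aligned}
\Delta_s(g)\ge{}&\sum_{d\in D_s}\Big[\nu(d)\frac{|\gamma_{d_A}|^2+|\gamma_{d_B}|^2}2-(1+\zeta)\frac{\nu(d)^2}{\pi(d)}|\bar\gamma_d|^2\Big]\\
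&+\delta\Big[\lambda-(1+\zeta^{-1})\,\delta\sum_{d\in D_s}\frac{\|w_d\|^2}{\pi(d)}\Big]\|\psi\|^2.
\end{aligned}\tag{3.8}$$

The first line is a quadratic form in the variables $\gamma_j$, where $j\ne j_0$ occurs in $D_s$. At $\zeta=0$ and $\nu=\pi=\pi_0$, it equals
$$\tfrac14\sum_{d\in D_s}\pi_0(d)\,|\gamma_{d_A}-\gamma_{d_B}|^2.$$
This form is positive definite, because $D_s$ is connected and $\gamma_{j_0}=0$. By continuity, the first line stays positive definite for some fixed $\zeta>0$ and all $p$ near $p_0$. With this $\zeta$, the second line of (3.8) is nonnegative once $\delta$ is small.

There are finitely many events, so condition 4 holds for all $p$ near $p_0$ with $\beta(p)>0$. Theorem 2.2 now shows that $p$ is keyless. ∎

### 3.3 Examples of linked facets

Let the outputs lie in $\mathbb Z_m$, $m\ge2$, and let $[\,\cdot\,]$ denote the residue in $\{0,\dots,m-1\}$. Write $a_x,b_y$ for the outputs on inputs $x,y$, and put
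$$r_1=[a_0-b_0],\quad r_2=[b_0-a_1],\quad r_3=[a_1-b_1],\quad r_4=[b_1-a_0-1].$$
The CGLMP inequality [7], in the form given in [2], is $\sum_i\mathbb E\,r_i\ge m-1$. For $m=2$ it is the CHSH inequality. It has a quantum violation for every $m$ [7] and defines a facet [18]. It still defines a facet when the parties are given further inputs on which it does not depend [24].

**Lemma 3.3.** *These facets are linked, for every $m$ and any number of further inputs.*

*Proof.* It suffices to join any two members of $D_s$, within $D_s$, by changing one output at a time. Outputs on further inputs can be changed freely unless $s$ fixes them, so only $a_0,b_0,a_1,b_1$ matter.

A tight assignment of these four outputs is determined by any one of them together with nonnegative integers $r_1,\dots,r_4$ of sum $m-1$. The $r_i$ lie on a cycle. Changing one output by $\pm1$ transfers a unit between the two neighboring $r_i$ in which it appears.

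If $s$ fixes two of the four outputs, it fixes one $r_i$. The two free outputs then permit any redistribution among the other three $r_i$. If $s$ fixes one output, the three free outputs permit any redistribution among all four. If $s$ fixes none, we can in addition increase $a_0$ by one, after first arranging that $r_4\ge1$. In each case $D_s$ is connected. ∎

### 3.4 Comparison to earlier bounds

In [10], Eve degrades her record using the announced inputs, until the outputs of Alice and Bob become conditionally independent. With secret inputs this cannot work for any nonlocal box. A processing of $Z$ that made $(a,x)$ and $(b,y)$ conditionally independent would be a local hidden variable; see also [3], [20].

Two other bounds are also positive on boxes that violate CHSH. The intrinsic nonlocality of [15] vanishes only on local boxes. The distillable key of a state realizing the box [6] is positive because every state that violates CHSH is distillable [19]. For the same reason, the states of [9], [22] cannot violate CHSH.

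Gohari, Günlü and Kramer [12] showed that, for a classical source, Eve need only be less noisy than a variable that decouples Alice from Bob. This is the tool used in [23], and it is related to the auxiliary receivers of [13]. Mean-square comparison of receivers goes back at least to [17], and comparisons through signed linear estimators were recently developed for quantum channels [14], [28]. Definition 2.1 builds on these ideas. What it adds is a decoupling receiver that is noncommutative, although the actual eavesdropper is classical.

**Remark 3.4.** Noncommutativity is necessary. Conditions 2–4 imply $T_s\omega=N_s\omega$, so $s\mapsto T_s\omega$ obeys the no-signaling equations. Suppose that all the matrices $P_{a|x},R_{b|y}$ are diagonal in one basis. For each coordinate $j$ with $\omega_j\ne0$, the function $(P_{a|x})_{jj}(R_{b|y})_{jj}$ then obeys these equations. It is therefore a nonnegative multiple of a product box. By condition 2, $p$ is local.

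## 4. Isotropic CHSH Box

Let $x,y\in\{0,1\}$ and $a,b\in\{\pm1\}$. The isotropic box with CHSH value $S$ is
$$p^{S}(a,b|x,y)=\tfrac14\Big(1+(-1)^{xy}ab\,\tfrac S4\Big).$$
It is nonlocal for $S>2$. Put
$$\sigma_k=\begin{pmatrix}\cos\frac{k\pi}4&\sin\frac{k\pi}4\\[2pt] \sin\frac{k\pi}4&-\cos\frac{k\pi}4\end{pmatrix},\qquad\phi=\frac{|00\rangle+|11\rangle}{\sqrt2},$$
so that $\langle\phi,(\sigma_k\otimes\sigma_l)\phi\rangle=\cos\frac{(k-l)\pi}4$. The box with $S=2\sqrt2\,\theta$ results from the Werner state $\theta\phi\phi^*+(1-\theta)I/4$ when Alice measures $\sigma_0,\sigma_2$ and Bob measures $\sigma_1,\sigma_{-1}$.

Label each input–output pair of a party by the index $k\in\mathbb Z_8$ of its projector $(I+\sigma_k)/2$. Alice has the even labels and Bob the odd ones. An event is *winning* if its two labels differ by $\pm1$, and *losing* if they differ by $\pm3$.

The tight deterministic boxes are the eight arcs $d_k=\{k,k+1,k+2,k+3\}$. The losing event $s_k=\{k,k+3\}$ belongs to $d_k$ and to no other arc. Hence $c_{d_k}(r)=r(s_k)$. The box $p^{2}$ is the uniform mixture of the arcs.

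**Claim 4.1.** *The box $p^S$ is keyless for $2<S\le2.0002$.*

*Proof.* We use the construction of Section 3.2, with a direct estimate in place of (3.2). Take $p_0=p^2$, $p_*=p^{2\sqrt2}$ and $\beta=(S-2)/(2\sqrt2-2)$. Let the POVM elements be $E_k=(I+\eta\sigma_k)/2$, with
$$\lambda=\frac1{60},\qquad\tau:=\eta^2=\frac{1+\lambda(\sqrt2-1)}{\sqrt2}=0.71198\ldots$$
The CHSH operator is $\sqrt2\,\tau(\sigma_0\otimes\sigma_0+\sigma_2\otimes\sigma_2)$. Thus $\phi$ is an eigenvector of $\sum_s\beta_sT'_s$ with eigenvalue $\lambda$. As in Lemma 3.2, identity (3.1) holds with
$$w_{d_k}=\chi_k-\lambda\,\frac{1-1/\sqrt2}4\,\phi,\qquad\chi_k:=T'_{s_k}\phi.$$
The weights do not depend on $d$. They are $\nu=(1-\delta)/8$ and $\bar\pi:=\pi(d)=(1-q)/8$, and they satisfy
$$\delta<0.0145,\qquad\nu\le\bar\pi,\qquad1/\bar\pi<8.01.$$

Fix $s$ and $g=(\gamma,\psi)$. Let $G=\langle\psi,T'_s\psi\rangle$ and $\langle w,w'\rangle_s=\langle w,(T'_s)^{-1}w'\rangle$. By Cauchy–Schwarz, $|\langle w,\psi\rangle|^2\le\|w\|_s^2\,G$. From $E_k^{-1}=2(I-\eta\sigma_k)/(1-\tau)$ we get
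$$\|\phi\|_s^2=\frac{4(1\pm\tau/\sqrt2)}{(1-\tau)^2}<73,\qquad\|w_{d_k}-\chi_k\|_s<0.011.$$
Since $p_*(s)<0.427$, the last term subtracted in (3.5) is at most $0.52\,\delta G$. By (3.6), we may assume that $\sum_{d\in D_s}\bar\gamma_d=0$.

Suppose first that $s=s_k$ is losing. Then $D_s=\{d_k\}$ and $\|\chi_k\|_s^2=p'(s_k)<1/8$, so $\|w_{d_k}\|_s^2<0.14$. Therefore
$$\Delta_s(g)\ge\delta G\,(1-0.52-8.01\cdot0.14\,\delta)\ge0.$$

Now suppose that $s$ is winning. By symmetry we may take $s=\{0,1\}$, so that $D_s=\{d_{-2},d_{-1},d_0\}$. The identity
$$E_{k\pm2}E_k^{-1}E_{k\pm2}=\frac{(1+\tau)I+2\eta\sigma_{k\pm2}-\eta(1-\tau)\sigma_k}{2(1-\tau)}$$
gives
$$\begin{aligned}
\|\chi_{-2}\|_s^2=\|\chi_0\|_s^2&=\frac{1+\tau-\tau(3-\tau)/\sqrt2}{4(1-\tau)}=0.486\ldots,\\
\|\chi_{-1}\|_s^2&=\frac{(1+\tau)^2-\tau\big[4+4(1-\tau)-(1-\tau)^2\big]/\sqrt2}{4(1-\tau)^2}=1.141\ldots
\end{aligned}$$
Also,
$$\langle\chi_{-2},\chi_0\rangle_s=\langle\phi,(E_{-2}\otimes E_3)\phi\rangle=\frac{1-\tau/\sqrt2}4=0.124\ldots$$

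Let $\xi=(\langle w_d,\psi\rangle)_{d\in D_s}$ and $\bar\gamma=(\bar\gamma_d)_{d\in D_s}$. Denote by $\xi^{(i)}$ and $\bar\gamma^{(i)}$, $i=0,1,2$, their coordinates in the orthonormal basis
$$(1,1,1)/\sqrt3,\qquad(1,0,-1)/\sqrt2,\qquad(1,-2,1)/\sqrt6.$$
Then $\bar\gamma^{(0)}=0$, and the values above give
$$\|\xi\|^2\le(2\cdot0.711^2+1.081^2)\,G\le2.18\,G,\qquad|\xi^{(1)}|^2\le\tfrac12\|\chi_{-2}-\chi_0\|_s^2\,G\le0.37\,G.\tag{4.1}$$

The three edges of $D_s$ form a path. Number its strategies $1,\dots,4$. The sum in (3.4) equals $\nu\|\gamma'\|^2$, where $\gamma'=(\gamma_1/\sqrt2,\gamma_2,\gamma_3,\gamma_4/\sqrt2)$. We have $\bar\gamma=L\gamma'$ for a matrix $L$ with
$$LL^*=\frac14\begin{pmatrix}3&1&0\\1&2&1\\0&1&3\end{pmatrix}.$$
The three basis vectors are eigenvectors of $LL^*$, with eigenvalues $1$, $3/4$ and $1/4$. Consequently
$$\|\gamma'\|^2\ge\tfrac43|\bar\gamma^{(1)}|^2+4|\bar\gamma^{(2)}|^2.$$
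Apply (3.7) with $\zeta=1/3$ in coordinate 1 and with $\zeta=3$ in coordinate 2. Using (4.1), we find
$$\begin{aligned}
\frac{\|\nu\bar\gamma+\delta\xi\|^2}{\bar\pi}&\le\nu\|\gamma'\|^2+\frac{\delta^2}{\bar\pi}\Big(\tfrac43\|\xi\|^2+\tfrac83|\xi^{(1)}|^2\Big)\\
&\le\nu\|\gamma'\|^2+8.01\cdot3.9\,\delta^2G.
\end{aligned}$$
Since $8.01\cdot3.9\cdot0.0145<0.46$, it follows that $\Delta_s(g)\ge\delta G\,(1-0.52-0.46)\ge0$. Theorem 2.2 applies. ∎

The effect is not special to the isotropic box, and it persists when a separate key-generation setting is added.

**Corollary 4.2.** *In each of the following families there is a nonempty open interval of $\theta$ on which the box is nonlocal and keyless.*

1. *The mixtures $\theta p+(1-\theta)/4$, where $p$ is any nonlocal box with binary inputs and outputs.*
2. *The boxes of the standard protocol [1], in which Alice measures $\sigma_0,\sigma_2$ and Bob measures $\sigma_1,\sigma_{-1},\sigma_0$ on the Werner state.*

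*Proof.* In the first case, $p$ violates CHSH after a relabeling [11]. The mixture attains $S=2$ at some $\theta_0<1$. At that point the weight of $d_k$ is the probability of $s_k$, which is positive.

In the second case, take $\theta_0=1/\sqrt2$. Choose an arc uniformly, and let Bob's third output equal $a_0$ with probability $(1+\theta_0)/2$. Under this choice $a_0$ and $a_1$ are independent and uniform, so it reproduces the box. All sixteen tight deterministic boxes receive positive weight.

In both cases, Theorem 3.1 and Lemma 3.3 apply for $\theta$ slightly above $\theta_0$. ∎

The violation in Claim 4.1 is small, but it can be amplified without creating a key.

**Corollary 4.3.** *For every $\varepsilon>0$ there is a two-player game that local boxes win with probability at most $\varepsilon$, and that some keyless quantum box wins with probability at least $1-\varepsilon$.*

*Proof.* Regard $m$ copies of $p^{2.0002}$ as a single box. It is keyless, since a protocol using $n$ copies of it is a protocol using $mn$ copies of $p^{2.0002}$. Play $m$ CHSH games in parallel, and declare success if a fraction of at least $3/4+10^{-5}$ of them is won.

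Our box wins the games independently, each with probability $1/2+S/8=3/4+2.5\cdot10^{-5}$. Its success probability therefore tends to one.

Rao's concentration theorem [25] states that, for a game of local value $\omega_0$ and any fixed $c>0$, local players win a fraction of at least $\omega_0+c$ of $m$ parallel copies with probability exponentially small in $m$. For CHSH, $\omega_0=3/4$. Taking $m$ large completes the proof. ∎

## 5. Conclusion

A letter-by-letter comparison between Eve and a noncommutative virtual receiver gives a converse that covers all device-independent protocols (Theorem 2.2). It applies to an open set of nonlocal boxes next to every linked facet with a quantum violation (Theorem 3.1), including the CHSH and CGLMP facets. Bell nonlocality is therefore not sufficient for device-independent key distribution. The eavesdropper acts independently on each box and stores only classical data, so the conclusion also holds against collective, coherent and no-signaling adversaries.

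We have not determined the largest CHSH value at which the isotropic box is keyless. The constant $2.0002$ is not optimized, and its interval is much narrower than those known when the inputs are announced [10]. We also do not know whether Theorem 3.1 holds for facets that are not linked.

## References

[1] A. Acín, N. Brunner, N. Gisin, S. Massar, S. Pironio and V. Scarani. Device-independent security of quantum cryptography against collective attacks. *Phys. Rev. Lett.*, 98:230501, 2007.

[2] A. Acín, R. Gill and N. Gisin. Optimal Bell tests do not require maximally entangled states. *Phys. Rev. Lett.*, 95:210402, 2005.

[3] A. Acín, N. Gisin and Ll. Masanes. From Bell's theorem to secure quantum key distribution. *Phys. Rev. Lett.*, 97:120405, 2006.

[4] W. N. Anderson and R. J. Duffin. Series and parallel addition of matrices. *J. Math. Anal. Appl.*, 26:576–594, 1969.

[5] J. Barrett, L. Hardy and A. Kent. No signaling and quantum key distribution. *Phys. Rev. Lett.*, 95:010503, 2005.

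[6] M. Christandl, R. Ferrara and K. Horodecki. Upper bounds on device-independent quantum key distribution. *Phys. Rev. Lett.*, 126:160501, 2021.

[7] D. Collins, N. Gisin, N. Linden, S. Massar and S. Popescu. Bell inequalities for arbitrarily high-dimensional systems. *Phys. Rev. Lett.*, 88:040404, 2002.

[8] I. Csiszár and J. Körner. Broadcast channels with confidential messages. *IEEE Trans. Info. Theory*, 24:339–348, 1978.

[9] I. Faisal. Bound entanglement with negative partial transpose exists in every local dimension at least three. arXiv:2611.34921, 2026.

[10] M. Farkas, M. Balanzó-Juandó, K. Łukanowski, J. Kołodyński and A. Acín. Bell nonlocality is not sufficient for the security of standard device-independent quantum key distribution protocols. *Phys. Rev. Lett.*, 127:050503, 2021.

[11] A. Fine. Hidden variables, joint probability, and the Bell inequalities. *Phys. Rev. Lett.*, 48:291–295, 1982.

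[12] A. Gohari, O. Günlü and G. Kramer. Coding for positive rate in the source model key agreement problem. *IEEE Trans. Info. Theory*, 66:6303–6323, 2020.

[13] A. Gohari and C. Nair. Outer bounds for multiuser settings: the auxiliary receiver approach. *IEEE Trans. Info. Theory*, 68:701–736, 2022.

[14] C. Hirche. Quantum estimation, channel orders, and private capacity. arXiv:2610.03706, 2026.

[15] E. Kaur, M. M. Wilde and A. Winter. Fundamental limits on key rates in device-independent quantum key distribution. *New J. Phys.*, 22:023039, 2020.

[16] H. Kosaki. Relative entropy of states: a variational expression. *J. Operator Theory*, 16:335–348, 1986.

[17] A. Makur and Y. Polyanskiy. Comparison of channels: criteria for domination by a symmetric channel. *IEEE Trans. Info. Theory*, 64:5704–5725, 2018.

[18] Ll. Masanes. Tight Bell inequality for d-outcome measurements correlations. *Quantum Inf. Comput.*, 3:345–358, 2003.

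[19] Ll. Masanes. Asymptotic violation of Bell inequalities and distillability. *Phys. Rev. Lett.*, 97:050503, 2006.

[20] Ll. Masanes, A. Acín and N. Gisin. General properties of nonsignaling theories. *Phys. Rev. A*, 73:012112, 2006.

[21] C. Nair and A. El Gamal. An outer bound to the capacity region of the broadcast channel. *IEEE Trans. Info. Theory*, 53:350–355, 2007.

[22] OpenAI. Entanglement with zero distillable secret key in local dimension ten. Preprint, github.com/openai/math, 2026.

[23] J. Pauwels, N. Gisin and R. Renner. Bipartite bound information exists. arXiv:2607.25838, 2026.

[24] S. Pironio. Lifting Bell inequalities. *J. Math. Phys.*, 46:062112, 2005.

[25] A. Rao. Parallel repetition in projection games and a concentration bound. *SIAM J. Comput.*, 40:1871–1891, 2011.

[26] S. Sun, D. Bhatti and D. Elkouss. Existence of bound secrecy in six-state quantum key distribution. arXiv:2611.37185, 2026.

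[27] L. Wooltorton, P. Brown and R. Colbeck. Device-independent quantum key distribution with arbitrarily small nonlocality. *Phys. Rev. Lett.*, 132:210802, 2024.

[28] C. Zhu and X. Wang. Quantum incapacity from observable shadows. arXiv:2607.24693, 2026.
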